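# Ricci Flow with Surgery on Four-manifolds with Positive Isotropic Curvature, without Noncollapsing

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a short proof of the theorem of Hamilton and Chen–Zhu on Ricci flow with surgery for compact four-manifolds with positive isotropic curvature and no essential incompressible space form. The proof uses no volume or injectivity radius estimate, no ancient solutions and no standard solution. The high curvature region is controlled by one bounded supersolution of the heat equation. The surgeries are finite in number because every component that still needs surgery flows smoothly for a definite time.

## 1. Introduction

A family of Riemannian metrics $g(t)$ is a solution to the **Ricci flow** if
$$\partial_t g=-2\,\mathrm{Ric}.\tag{1.1}$$
Hamilton introduced this equation in [Ha1]. There and in [Ha2] he used it to deform positively curved metrics in dimensions three and four to round ones. Under weaker hypotheses the curvature may blow up on only part of the manifold, and one has to cut that part out and restart the flow. The topology can be read off if finitely many such surgeries exhaust the manifold.

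In [Ha3] Hamilton set up this program for four-manifolds with **positive isotropic curvature**, meaning that $R_{1313}+R_{1414}+R_{2323}+R_{2424}>2R_{1234}$ in all orthonormal frames. A submanifold $\mathbb S^3/\Gamma\subset M^4$ whose fundamental group injects is an **incompressible space form**. It is **essential** if $\Gamma\neq1$, except when $\Gamma=\mathbb Z_2$ and the submanifold is one-sided. Hamilton assumed that no essential one exists.

The finiteness of the number of surgeries was proved by Chen and Zhu [CZ], who carried Perelman's scheme [P1], [P2] over to dimension four. That scheme needs the reduced volume, a compactness theory for ancient $\kappa$-solutions, and an analysis of the standard solution. It also needs a long induction that carries noncollapsing and canonical neighborhoods across surgeries of increasing precision. The later treatments known to us, in dimension four [CTZ], [Hu] and in higher dimensions [Br], [BT], follow the same scheme.

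We replace these ingredients by three observations about the function
$$q=\frac13-\frac{|Rm|^2}{R^2},$$
which vanishes on the round cylinder.

First, at high curvature one has $\mathrm{Ric}\le\theta R$ with $\theta<\frac12$. The Bianchi identity then makes $1-e^{-\lambda q}$, up to small errors, a nonnegative supersolution of the heat equation whose source dominates $|\nabla\log R|^2$. The logarithmic Harnack inequality turns this into pointwise derivative estimates for the curvature.

Second, the same Harnack inequality shows that positivity of $q$ spreads to all bounded distances. Together with the strong maximum principle, this bounds the curvature at bounded distance and produces the necks and caps.

Third, a new singularity can be traced back to a long thin cylinder in the metric left by the previous surgery, and we cut so that no such cylinder is left. Hence every estimate concerns a single smooth solution, and the precision of the surgery is fixed once and for all.

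A **tube** is a copy of $\mathbb S^3\times\mathbb I$, and a **cap** is a copy of $\mathbb B^4$ or $\mathbb{RP}^4\setminus\mathbb B^4$. We call a closed manifold **standard** if it is diffeomorphic to $\mathbb S^4$, $\mathbb{RP}^4$, $\mathbb{RP}^4\#\mathbb{RP}^4$, $\mathbb S^3\times\mathbb S^1$ or the nonorientable bundle $\mathbb S^3\tilde\times\mathbb S^1$. We prove the main theorem of [CZ].

**Theorem 1.1.** *Let $(M,g)$ be a compact four-manifold with positive isotropic curvature and no essential incompressible space form. There are times $0=t_0<\dots<t_{m+1}<\infty$ and smooth solutions $g^{(k)}(t)$ to (1.1) on $M_k\times[t_k,t_{k+1})$, $0\le k\le m$, with $(M_0,g^{(0)}(0))=(M,g)$. Each $M_k$ is compact, possibly disconnected, and $g^{(k)}$ has positive isotropic curvature and becomes singular at $t_{k+1}$. Moreover:*

(i) *for $k<m$, the solution $g^{(k)}$ extends smoothly to the time $t_{k+1}$ on an open set $\Omega_k\subset M_k$;*

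(ii) *for $k<m$, a compact domain $N_k\subset(\Omega_k,g^{(k)}(t_{k+1}))$ with smooth boundary is identified isometrically with a domain in $(M_{k+1},g^{(k+1)}(t_{k+1}))$;*

(iii) *for $k<m$, the set $M_k\setminus N_k$ is a disjoint union of finitely many tubes and caps, and $M_{k+1}\setminus N_k$ is a disjoint union of finitely many balls;*

(iv) *every component of $M_m$ is standard.*

As in [CZ], a standard component may disappear at an intermediate time. In (iii) it counts as two caps or two tubes. Remark 5.2 treats the stricter reading in which the pieces are connected components.

**Corollary 1.2.** *If such an $M$ is connected, it is diffeomorphic to a connected sum of copies of $\mathbb S^4$, $\mathbb{RP}^4$, $\mathbb S^3\times\mathbb S^1$ and $\mathbb S^3\tilde\times\mathbb S^1$.*

Several ideas are borrowed.

- The eigenvalue inequalities, the theory of necks and the conformal cap come from [Ha3].
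- Passing from pinching to gradient estimates through the Bianchi identity goes back to [Ha1]. The closest model for our use of it is the gradient estimate of Huisken and Sinestrari [HS] for mean curvature flow.
- The ratio $|Rm|^2/R^2$ was studied in dimension four by Margerin [Ma] and by Ni and Wallach [NW].
- The logarithmic Harnack inequality is due to Wang [Wa]; see [KS] for evolving metrics. A related lower bound for $R$ is [DWZ, Lemma 5.2].
- Applying the strong maximum principle to an extremal limit follows [BHS].
- Keeping only the region near low curvature follows [P2], and counting surgeries by a time gap occurs in [BBM].

We have not found the estimates of Section 3 without a noncollapsing hypothesis, or the argument of Lemma 5.1, in the literature.

Section 2 contains the quoted results and the pinching estimate. Section 3 studies smooth pinched solutions, and Section 4 describes them at the singular time. Section 5 proves Theorem 1.1. Two computations are placed in an appendix.

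## 2. Preliminaries

### 2.1 Notation and quoted results

Write the curvature operator on $\Lambda^2_+\oplus\Lambda^2_-$ in blocks $A,B,C$, normalized so that $\operatorname{tr}A=\operatorname{tr}C=R/2$, and put $a=R/6$. Then
$$|Rm|^2=|A|^2+|C|^2+2|B|^2,\qquad |\mathrm{Ric}-\tfrac R4g|=|B|.$$
Let $a_i,c_i$ be the eigenvalues of $A,C$ and $b_i$ the singular values of $B$, in increasing order. Positive isotropic curvature means $a_1+a_2>0$ and $c_1+c_2>0$.

Put $\Box=\partial_t-\Delta$. In an evolving frame, $\Box Rm$ is the right side of the system [Ha2]
$$A'=A^2+2A^\#+BB^T,\quad B'=AB+BC+2B^\#,\quad C'=C^2+2C^\#+B^TB,\tag{2.1}$$
where $\#$ denotes the cofactor matrix. A prime on a function of the curvature means its derivative along (2.1).

The unit cylinder has curvature $\mathrm{Cyl}$, with $A=B=C=I$. Positive multiples of its conjugates are called **cylindrical**. The unit sphere has curvature $\mathrm{Sph}$, with $A=C=2I$ and $B=0$.

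When $R>0$ we have $q\le\frac16$, with equality exactly for constant curvature. Also $|B|^2\le3a^2(1-6q)$, and the eigenvalues of $\mathrm{Ric}-\frac R4g$ are at most $\frac{\sqrt3}2|B|$ in absolute value. Hence
$$\tfrac34qR\le\mathrm{Ric}\le(\tfrac12-\tfrac34q)R.\tag{2.2}$$

We quote the following results.

**(F1)** [Ha2] Call a set of curvature operators **invariant** if it is closed, convex, and preserved by $O(4)$ and by (2.1). The Ricci flow on a compact manifold preserves the condition that $Rm$ lies in such a set.

**(F2)** [Sh], [KL, Appendix D] A bound for $|Rm|$ on a parabolic neighborhood bounds all its derivatives on a smaller one. The bounds up to a given order hold down to the initial time if they hold initially.

**(F3)** [P1, Lemma 8.3(b)] If $\mathrm{Ric}\le r^{-2}$ on $B_t(x,r)\cup B_t(y,r)$, then $\frac d{dt}d_t(x,y)\ge-\mathrm{const}/r$.

**(F4)** [Ma] A compact connected four-manifold with $R>0$ and $q>0$ is diffeomorphic to $\mathbb S^4$ or $\mathbb{RP}^4$. We need only an easy case, which is derived in the appendix.

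**(F5)** Every diffeomorphism of $\mathbb S^3$ is isotopic to an isometry [Ce], and any two smooth balls in a connected manifold are ambiently isotopic [Pa]. Thus two caps glued together, and $\mathbb S^3$-bundles over the circle, are standard. The complement of a ball in $\mathbb S^4$ or $\mathbb{RP}^4$ is a cap.

A **$\delta$-neck of curvature $Q$** is a local diffeomorphism $\Phi:\mathbb S^3\times(-\delta^{-1},\delta^{-1})\to M$ such that $\frac Q6\Phi^*g$ is $\delta$-close to the unit cylinder in $C^{[1/\delta]}$. Its **center** is $\Phi(\mathbb S^3\times\{0\})$. As in [Ha3], $\Phi$ need not be injective.

We call $x$ a **$\delta'$-neck point** if the following holds after scaling to $R(x)=1$. On the closed ball of radius $1/\delta'$ about $x$, the curvature is at distance less than $\delta'$ from a cylindrical operator with $R=1$, and $|\nabla^kRm|<\delta'$ for $1\le k\le1/\delta'$.

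**(F6)** [Ha3, Sections C2, C3 and Theorem C4.1] For each small $\delta$ there is $\delta'$ with the following property. In a compact four-manifold with positive isotropic curvature, every $\delta'$-neck point $x$ lies on a closed embedded hypersurface, its **leaf**, which is the center of a $\delta$-neck of curvature $R(x)$. The leaves foliate an open set, and the two-sided leaves are incompressible.

We recall why (F6) requires no injectivity radius. The leaves are the images of the nearly horizontal spheres of constant mean curvature. There is exactly one through each point, so they are embedded even when the necks are not. For incompressibility one cuts along the leaf, makes the metric a product near the boundary, and doubles. A least area compressing disc would double to a stable minimal sphere, contradicting [MM]. See also the appendix of [Br].

The leaf through $x$ has diameter less than $8R(x)^{-1/2}$. It has positive Ricci curvature, so it is a space form [Ha1]. Suppose that $M$ has no essential incompressible space form. Then the two-sided leaves are spheres. A one-sided leaf is double covered by the nearby leaves, which are two-sided. So it is an $\mathbb{RP}^3$, and its small foliated neighborhoods are caps.

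### 2.2 Pinching

**Proposition 2.1.** *There are a constant $\theta<\frac12$ and an open convex $O(4)$-invariant cone $\mathcal O\subset\{R>0,\ q>0\}$, containing $(1-h)\mathrm{Cyl}+h\,\mathrm{Sph}$ for $0<h\le1$, with the following property. Given $0<\eta\le1$ and a compact set of operators with positive isotropic curvature, there is an invariant set $\mathcal K$ containing that set and $\mathcal O$. Its nonzero elements have positive isotropic curvature, and for some $\rho>0$ they satisfy*
$$|Rm|^2\le(\tfrac13+\eta)(R+\rho)^2,\qquad \mathrm{Ric}\le\theta(R+\rho),\qquad \max(a_3,c_3)\le\tfrac43a\ \text{ if }R\ge\rho.\tag{2.3}$$

**Proof.** Put $\alpha=\frac12(a_1+a_2)$, $\gamma=\frac12(c_1+c_2)$ and $u=\sqrt{\alpha\gamma}$. These functions are concave and at most $a$. From (2.1) we get $a'=3a^2+\frac13|B|^2$ and
$$\alpha'\ge\alpha^2+2a_3\alpha+b_1b_2,\quad b_3'\le(a_3+c_3)b_3+2b_1b_2,\quad a_3'\le a_3^2+2\alpha^2+b_3^2,$$
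and likewise for $\gamma$ and $c_3$. Since $0\le b_1b_2\le b_3^2$ and $a_3=3a-2\alpha$, it follows that
$$\Big(\log\frac{b_3}u\Big)'\le-u-b_1b_2\Big(\frac1u-\frac2{b_3}\Big)\le-u\min\Big\{1,\Big(\frac{b_3}u-1\Big)^2\Big\},\tag{2.4}$$
$$\Big(\frac{a_3}a\Big)'\le\frac\alpha{a^2}\Big(\frac23b_3^2-3a(a_3-a)\Big).\tag{2.5}$$

Let $\mu$ be the largest Ricci eigenvalue. If $R=6$ and $q\ge0$, then $\mu\le3$ by (2.2). Equality forces the Weyl tensor to vanish and $\mathrm{Ric}=\mathrm{diag}(3,1,1,1)$. At this operator $\mu'=6$ and $R'=24$, so $(\log(\mu/R))'=-2$. By compactness there are $k_1\in(1,1.05)$ and $\theta_1\in(\frac13,\frac12)$ such that
$$(\log(\mu/R))'\le-a\quad\text{whenever }|Rm|^2\le\tfrac13k_1^2R^2\text{ and }\mu\ge\theta_1R>0.\tag{2.6}$$
Fix $\theta\in(\theta_1,\frac12)$ and define
$$\mathcal O=\{R>0,\ q>0,\ \max(a_3,c_3)<\tfrac54a,\ b_3<u,\ \mu<\theta_1R\}.$$

Choose $k_0$ large and then $\epsilon$ small. The cone $\mathcal C=\{\alpha,\gamma\ge\epsilon a,\ b_3\le k_0u\}$ then contains $\mathcal O$ and the given compact set. It is invariant by (2.4) and (2.5), since $b_3^2\le k_0^2\epsilon a^2$ where $\alpha=\epsilon a$. On $\mathcal C$, both $|Rm|$ and $u$ are comparable to $a$.

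We shrink $\mathcal C$ by the following **improvement step**. Let $\mathcal K_0\subset\mathcal C$ be invariant, and let $\psi$ be $u$, $a$ or $R$. Let $\phi\ge0$ be convex, $O(4)$-invariant and homogeneous of degree one. Suppose that $(\log(\phi/\psi))'\le-\epsilon'a$ at all points of $\mathcal K_0$ where $\phi\ge k\psi$ and $a$ is large. Then
$$\mathcal K_0\cap\{\phi\le k\psi+\Lambda\psi^{1-\sigma}\}$$
is invariant for small $\sigma>0$ and all large $\Lambda$.

Indeed, this set is closed and convex. Where $(\phi/\psi-k)\psi^\sigma\ge\Lambda$, the value of $a$ is large, because $\phi/\psi$ is bounded. There $(\log(\phi/\psi-k))'\le-\epsilon'a$, while $(\log\psi)'\le\mathrm{const}\cdot a$. So $(\phi/\psi-k)\psi^\sigma$ decreases.

Put $k_2=\min(k_1,\sqrt{1+3\eta})$. We apply the step three times, each time with $\Lambda$ so large that the compact set is retained. The cone $\mathcal O$ is retained automatically.

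First take $(\phi,\psi)=(b_3,u)$ and $1<k<k_2$, using (2.4). This gives $b_3\le k_2u$ for large $a$.

Next take $(\phi,\psi,k)=(\max(a_3,c_3),a,\frac54)$, using (2.5) and $\frac23k_2^2<\frac34$. For large $a$, the numbers $x=a_3/a-1$ and $y=c_3/a-1$ now lie in $[0,\frac13]$. Hence
$$|Rm|^2/a^2\le6+6x^2+6y^2+6k_2^2(1-\tfrac x2)(1-\tfrac y2)\le12k_2^2,$$
that is, $|Rm|^2\le\frac13k_2^2R^2$.

Finally take $(\phi,\psi,k)=(\mu,R,\theta_1)$, using (2.6). This gives $\mu\le\theta R$ for large $a$. The remaining part of the resulting set $\mathcal K$ is bounded, so (2.3) holds for large $\rho$. $\#$

The next two lemmas are proved in the appendix.

**Lemma 2.2.** *If $a>0$ and $\max(a_3,c_3)\le\frac53a$, then $q'\ge0$. Equality holds only for cylindrical operators and for constant curvature.*

**Lemma 2.3.** *There is $\delta_0>0$ with the following property. If $\Phi$ is a $\delta_0$-neck of curvature $Q$, then the metric $\Phi^*g$ on $\mathbb S^3\times(-1,0]$ extends smoothly over a ball attached along $\mathbb S^3\times\{0\}$, so that:*

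(a) *each curvature operator of the ball is a convex combination of one from the neck and an element of $\mathcal O$ whose scalar curvature exceeds all those of the neck;*

(b) *after scaling to $Q=1$, the diameter of the ball and $|\nabla^jRm|$, $j\le2$, are universally bounded, and the ball has constant curvature near its tip.*

The ball is attached abstractly. So it does not matter whether the necks we use overlap.

### 2.3 The heat equation

On a compact solution to (1.1), let $P_{s,t}$ be the solution operator of $\Box f=0$ from time $s$ to time $t$. It preserves positivity and constants.

**Lemma 2.4.** (a) *If $f>0$ and $\Box f\ge0$ on $[s,t]$, then*
$$P_{s,t}(\log f(\cdot,s))(y)\le\log f(x,t)+\frac{d_t(x,y)^2}{4(t-s)}.$$

(b) *There is a universal $\epsilon_0\in(0,\frac12)$ with the following property. If $t-s\le\epsilon_0r^2$ and $|Rm|\le r^{-2}$ on $B_{t'}(x,r)$ for all $t'\in[s,t]$, then $P_{s,t}f(x)\ge\frac12\inf_{B_s(x,r)}f$ for every $f\ge0$.*

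**Proof.** (a) Along (1.1), a solution of $\Box v=0$ satisfies $\Box|\nabla v|^2=-2|\nabla^2v|^2$. Hence $|\nabla P_{r,t}v|\le P_{r,t}|\nabla v|$. Let $\gamma:[s,t]\to M$ be a minimizing geodesic of $g(t)$ from $y$ to $x$. Since $\Box\log f\ge|\nabla\log f|^2$,
$$\frac d{dr}\big(P_{r,t}\log f(\cdot,r)\big)(\gamma(r))\ge P_{r,t}\big(|\nabla\log f|^2-|\dot\gamma|\,|\nabla\log f|\big)(\gamma(r))\ge-\tfrac14|\dot\gamma|^2.$$
Now integrate in $r$.

(b) Let $\chi$ be a nonincreasing cutoff, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Put $\varphi=\chi(d_{t'}(x,\cdot)/r)$. By Laplacian comparison and (1.1), $\Box\varphi\le\mathrm{const}\cdot r^{-2}$ in the barrier sense. The maximum principle gives $P_{s,t}\varphi(x)\ge1-\mathrm{const}\cdot(t-s)r^{-2}$. $\#$

## 3. Pinched Solutions

For $0<\eta\le1$, an **$\eta$-pinched solution** is a solution to (1.1) on a compact connected four-manifold that has positive isotropic curvature and satisfies (2.3) with $\rho=\eta$. This property is kept on passing to a finite cover or multiplying the metric by $Q\ge1$. Multiplying by $Q\in[\eta,1)$ gives an $\eta/Q$-pinched solution.

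This section makes no topological assumption. From here until the appendix, $C$ and $c$ denote positive constants.

### 3.1 A bounded supersolution

Put
$$U=R+\eta,\qquad z=Rm/U,\qquad w=e^{\lambda(1/3+\eta)}-e^{\lambda|z|^2}.$$

**Lemma 3.1.** *There are universal constants $\lambda\ge1$ and $C$ such that every $\eta$-pinched solution satisfies*
$$0\le w\le C,\qquad\Box w\ge|\nabla\log U|^2-C\eta.\tag{3.1}$$
*On a possibly incomplete solution with $R>0$ that satisfies (2.3) with $\rho=\eta=0$, the function $w$ is an increasing function of $q$, and $\Box w\ge|\nabla z|^2+q'$.*

**Proof.** The tensor $S=\mathrm{Ric}/U$ is a contraction of $z$. The contracted Bianchi identity reads
$$\operatorname{div}S=(\tfrac12g-S)(\nabla\log U).$$
Since $S\le\theta<\frac12$, there is a universal $\lambda\ge1$ with
$$|\nabla\log U|^2\le\lambda|\nabla z|^2.\tag{3.2}$$
The function $\omega=|z|^2$ satisfies
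$$\Box\omega=2\langle\nabla\log U,\nabla\omega\rangle-2|\nabla z|^2+\omega'.$$
By (3.2), $2\langle\nabla\log U,\nabla\omega\rangle-\lambda|\nabla\omega|^2\le|\nabla z|^2$. Therefore
$$\Box w=-\lambda e^{\lambda\omega}(\Box\omega-\lambda|\nabla\omega|^2)\ge\lambda e^{\lambda\omega}(|\nabla z|^2-\omega').$$

Where $R\le\eta$, we have $\omega'\le CU\le2C\eta$. Where $R\ge\eta$, write $\omega=(\frac13-q)R^2/U^2$. Lemma 2.2 then gives $\omega'\le2\omega\eta R'/(RU)\le C\eta$. With (3.2) this proves (3.1). For $\eta=0$ we have $\omega=\frac13-q$, which gives the last statement. $\#$

### 3.2 Elliptic type estimate

**Proposition 3.2.** *There are universal constants $C_0,c,C_k'$ such that an $\eta$-pinched solution on $[0,t]$ has the following properties.*

(i) *For all $x,y$ and $0<\sigma\le t$,*
$$\log\frac{U(y,t)}{U(x,t)}\le C_0\big(1+\sigma U(y,t)\big)+\frac{d_t(x,y)^2}{4\sigma}.$$

(ii) *If $Q=U(x,t)+t^{-1}$, then $|\nabla^kRm|\le C'_kQ^{1+k/2}$ on $B_t(x,cQ^{-1/2})\times[t-cQ^{-1},t]$ for all $k\ge0$.*

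**Proof.** (i) We have $\Box U=2|\mathrm{Ric}|^2\ge0$, so $P_{s,t}U\le U(\cdot,t)$. By (3.1),
$$\Box(\log U-w)\le2|\mathrm{Ric}|^2/U+C\eta\le CU.$$
Since $w$ is bounded, Duhamel's formula gives
$$\log U(y,t)\le P_{t-\sigma,t}(\log U)(y)+C+C\sigma U(y,t).$$
Now apply Lemma 2.4(a) to $U$.

(ii) Put $H=e^{2C_0+1}$ and let $S\ge1/t$. Taking $\sigma=1/S$ in (i), we find
$$U(y,t)=S\ \Longrightarrow\ U(\cdot,t)>S/H\ \text{ on }B_t(y,S^{-1/2}).\tag{3.3}$$
By continuity along geodesics, this implies
$$U(x,t)\le S/H\ \Longrightarrow\ U(\cdot,t)<S\ \text{ on }B_t(x,S^{-1/2}).\tag{3.4}$$

To go back in time, suppose that $S\ge2/t$ and $U(x,t)<S/(2H)$. Suppose also that $U(x,s)=S$ for some $s\in[t/2,t)$, and take the last such $s$. Put $r=(2HS)^{-1/2}$. By (3.4) with $HS$ in place of $S$, we have $|Rm|\le r^{-2}$ on $B_{t'}(x,r)$ for $s\le t'\le t$. By (3.3), $U>S/H$ on $B_s(x,r)$.

If $t-s\le\epsilon_0r^2$, Lemma 2.4(b) gives $U(x,t)\ge P_{s,t}U(x)\ge S/(2H)$, which is false. Hence $U(x,\cdot)<S$ on $[t-c/S,t]$.

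By (3.4), $U<2HQ$ on $B_t(x,(2HQ)^{-1/2})$. Apply the preceding bound at each point of this ball with $S=4H^2Q$, and then use (F2). $\#$

### 3.3 Necks and bounded curvature at bounded distance

A **normalized sequence** consists of $\eta_i$-pinched solutions on $M_i\times[-\tau_i,0]$ and points $x_i\in M_i$, with
$$\eta_i\to0,\qquad\liminf\tau_i>0,\qquad R(x_i,0)=1.$$
If $\eta_i\to0$, any sequence of points whose scalar curvature and elapsed time are bounded below becomes normalized after rescaling.

By Proposition 3.2, the curvature and its derivatives are bounded on a parabolic neighborhood of $(x_i,0)$ of fixed size. We shrink it so that $\frac12\le R\le2$ there. After pulling back by the exponential map at $x_i$, a subsequence converges smoothly to a solution on $B\times[-c,0]$, where $B\subset\mathbb R^4$ is a ball. We call this a **local limit**. It satisfies (2.3) with $\rho=\eta=0$, so $q\ge0$ on it. These are the only limits we take.

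**Lemma 3.3.** *Suppose that on a local limit $q$ attains its minimum at the base point. Then $\nabla Rm\equiv0$. Moreover either the curvature is cylindrical everywhere, or $q\equiv\frac16$.*

**Proof.** By Lemmas 3.1 and 2.2 and the strong maximum principle, $w$ is constant. Hence $\nabla z=0$ and $q'=0$. Now use (3.2) and the equality case of Lemma 2.2. $\#$

**Lemma 3.4.** *Suppose that $q(x_i,0)\to0$ in a normalized sequence. Then for all $L$, all $k\ge1$ and all finite $\tau<\liminf\tau_i$,*
$$q\to0,\qquad\nabla^kRm\to0,\qquad R\to(1-\tfrac23t)^{-1}$$
*uniformly on $B_0(x_i,L)\times[-\tau,0]$. For any $\delta'$, the point $x_i$ is a $\delta'$-neck point for large $i$.*

**Proof.** By Lemma 3.3, every local limit has parallel cylindrical curvature, so it satisfies $\partial_tR=\frac23R^2$. This proves the assertion on a parabolic neighborhood of fixed size. Now recenter at points of that neighborhood and repeat. The limiting scalar curvature stays in $[(1+\tau)^{-1},1]$, so the steps have a fixed size and finitely many suffice. $\#$

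**Lemma 3.5.** *Suppose that $\liminf q(x_i,0)>0$ in a normalized sequence. Then there is $s>0$ with the following property. For every $L$ there is $c>0$ such that, for large $i$, we have $R\ge c$ and $q\ge c$ on $B_t(x_i,L)$ for $-s\le t\le0$.*

**Proof.** By Proposition 3.2(ii) there are $r,\epsilon>0$ such that $|Rm|\le r^{-2}$, $R\ge\frac12$ and $w\ge\epsilon$ on $B_t(x_i,r)$ for $-r^2\le t\le0$ and large $i$. Put $s=\epsilon_0r^2$. Let $-s\le t\le0$ and $y\in B_t(x_i,L)$. The lower bound for $R(y,t)$ follows from Proposition 3.2(i).

Put $\beta=w(y,t)+C\eta_is$, with $C$ as in (3.1). On $[t-s,t]$ consider
$$f(\cdot,t')=1+\beta^{-1}\big(w(\cdot,t')+C\eta_i(t'-t+s)\big).$$
Then $f\ge1$, $\Box f\ge0$ and $f(y,t)=2$. The two parts of Lemma 2.4 give
$$\tfrac12\log(1+\epsilon/\beta)\le P_{t-s,t}(\log f)(x_i)\le\log2+L^2/(4s).$$
So $\beta$ is bounded below. Since $\eta_i\to0$, so are $w(y,t)$ and $q(y,t)$. $\#$

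**Lemma 3.6.** *In a normalized sequence, suppose that $x_i$ is the midpoint of a minimizing geodesic $\gamma_i$ of $g_i(0)$ whose length tends to infinity. Then $q(x_i,0)\to0$.*

**Proof.** Otherwise pass to a subsequence to which Lemma 3.5 applies. By (2.2), $\mathrm{Ric}\ge c$ on $B_0(x_i,1)$. For each fixed $\ell>2$ we also have $\mathrm{Ric}>0$ on $B_0(x_i,\ell)$ when $i$ is large. The second variation formula gives
$$\frac c2\le\int_{-\ell}^{\ell}\Big(1-\frac{|s|}\ell\Big)^2\mathrm{Ric}(\dot\gamma_i,\dot\gamma_i)\,ds\le\frac6\ell,$$
which is false for large $\ell$. $\#$

**Proposition 3.7.** *In a normalized sequence, $\sup_{B_0(x_i,L)}R(\cdot,0)$ is bounded for every $L$.*

**Proof.** Suppose that, along a subsequence, $y_i\in B_0(x_i,L)$ and $Q_i=R(y_i,0)\to\infty$. By Lemma 3.4, $\liminf q(x_i,0)>0$. Consider the nonempty decreasing sets
$$\mathcal A_k=\{(i,y,t):\ i\ge k,\ -1/k\le t\le0,\ R(y,t)\ge k,\ d_t(x_i,y)\le L+1/k\},$$
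and put $q_*=\lim_k\inf_{\mathcal A_k}q$. By Lemma 3.5, $q_*>0$.

Choose $(i_k,p_k,s_k)\in\mathcal A_k$ at which $q\to q_*$, and put $r_k=R(p_k,s_k)^{-1/2}$. On a parabolic neighborhood of $(p_k,s_k)$ of size $cr_k$, the curvature is comparable to $r_k^{-2}$. By (F3), the distance to $x_{i_k}$ on it exceeds $d_{s_k}(x_{i_k},p_k)$ by at most $Cr_k$. So for each fixed $j$, this neighborhood lies in $\mathcal A_j$ once $k$ is large.

It follows that a local limit at $(p_k,s_k)$ has $q\ge q_*$, with equality at the base point. Lemma 3.3 gives $q_*=\frac16$. This is the largest possible value of $q$, so $q\to\frac16$ uniformly on $\mathcal A_k$.

By Proposition 3.2(i), $R\ge cQ_i$ on $B_0(y_i,20Q_i^{-1/2})$. By the argument just given, every local limit at points of these balls has constant curvature. So $|\nabla R|=o(R^{3/2})$ on the balls, and $\mathrm{Ric}\ge Q_i/5$ there for large $i$. Since $\pi\sqrt{15}<20$, Myers' argument shows that the ball is all of $M_i$. This contradicts $R(x_i,0)=1$. $\#$

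## 4. The Structure of Solutions at the Singular Time

Fix $\delta<\min(\delta_0/2,10^{-2})$ small enough for (F6), and let $\delta'$ be given by (F6). Neck points and leaves refer to these constants from now on.

**Theorem 4.1.** *For every $\tau>0$ there are $D,\eta>0$ with the following property. Consider an $\eta$-pinched solution on $M\times[t-\tau,t]$, where $M$ is not standard and has no essential incompressible space form. Then $Z=\{R(\cdot,t)\le1\}$ is nonempty. There is a compact domain $N$, bounded by two-sided leaves of $g(t)$, such that*
$$Z\subset\operatorname{int}N,\qquad N\subset\{d_t(\cdot,Z)\le D\},$$
*and every component of $M\setminus N$ is a tube or a cap.*

**Proof.** All distances are taken at time $t$, and $d(\cdot,\emptyset)=\infty$. A **positive cap** is a compact cap in $M$ that is bounded by a leaf and on which $q>0$.

**Step 1.** *For suitable $D$ and $\eta$, every $x$ with $d(x,Z)\ge D$ lies on a leaf that misses $Z$, or in the interior of a positive cap that misses $Z$.*

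Suppose not. Take counterexamples $x_i$ with $\eta_i\to0$ and $d(x_i,Z_i)\to\infty$, and normalize at $x_i$. This enlarges distances, since $R(x_i)>1$.

If $q(x_i)\to0$ along a subsequence, then $x_i$ is a neck point by Lemma 3.4. Its leaf has diameter less than $8$ and so misses $Z_i$, a contradiction. So Lemma 3.5 and Proposition 3.7 apply: for every $L$ and all large $i$,
$$q\ge c(L),\qquad c(L)\le R\le C(L)\qquad\text{on }B(x_i,L).\tag{4.1}$$
Since $M_i$ is not standard, (F4) shows that its diameter tends to infinity. Let $\gamma_i$ be minimizing geodesics from $x_i$ whose lengths tend to infinity.

*Finding a leaf.* Let $\ell_i\to\infty$ be at most half of both the length of $\gamma_i$ and $d(x_i,Z_i)$. Then $y_i=\gamma_i(\ell_i)$ is not in $Z_i$, so we may also normalize at $y_i$.

We have $R(y_i)\ell_i^2\to\infty$. Otherwise, along a subsequence and in the scale of $y_i$, the point $x_i$ would be at bounded distance and have unbounded curvature, contrary to Proposition 3.7. By Lemmas 3.6 and 3.4, $y_i$ is therefore a neck point for large $i$.

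This holds for every such sequence $\ell_i$, and along every subsequence. So there is a fixed $\ell$ such that, for large $i$, all points of $\gamma_i([\ell,2\ell])$ are neck points with $R\ell^2\ge10^4$. This segment is too long to lie in one leaf, and one-sided leaves are isolated. Hence some point $y=\gamma_i(s)$ of it lies on a two-sided leaf $\Sigma$. Put $r=R(y)^{-1/2}\le\ell/100$.

*The leaf bounds a domain of bounded size.* By (4.1) and Lemma 3.6, there is $L$, independent of $i$, such that no point of $\Sigma$ is the midpoint of a minimizing geodesic of length $2L$. The same $L$ can be chosen to work for the lifts of $\Sigma$ to all finite covers.

Suppose that $\Sigma$ did not separate $M_i$. In a cyclic cover of high degree, two opposite lifts of $\Sigma$ would separate two points that are both farther than $L$ from these lifts. A minimizing geodesic between the two points would contain such a midpoint. So $\Sigma$ separates. For the same reason, one of its closed sides $W$ lies within distance $L$ of $\Sigma$. For large $i$, the set $W$ misses $Z_i$ and the far end of $\gamma_i$.

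*The domain contains $x_i$.* Since $\operatorname{diam}\Sigma<8r$, the geodesic $\gamma_i$ meets $\Sigma$ only within $8r$ of $y$. If $x_i$ were outside $W$, both points $\gamma_i(s\pm40r)$ would be outside $W$. Their distances from $\Sigma$ lie between $32r$ and $40r$. They would thus lie in the same half of the neck centered on $\Sigma$, at distance less than $20r$ from each other. But their distance is $80r$. So $x_i\in\operatorname{int}W$.

*The domain is a cap.* By (4.1), $q>0$ on $W$ and on the neck. Attach to $W$ the ball of Lemma 2.3. The cone $\{R>0,\ q>0\}$ is convex and contains $\mathcal O$, so the resulting closed manifold has $R>0$ and $q>0$. By (F4) and (F5), $W$ is a positive cap. This contradiction completes Step 1.

**Step 2.** Cover the compact set $\{d(\cdot,Z)\ge D\}$ by the interiors of finitely many positive caps and closed foliated neighborhoods of leaves, all missing $Z$. Let $E$ be their union.

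The boundaries of two positive caps are equal or disjoint. So the caps are nested, or disjoint, or cover $M$. The last case is excluded by (F4). Hence the maximal positive caps of our collection are pairwise disjoint.

After their interiors are removed, $E$ is a union of leaves. Its leaf space is a finite union of circles, closed intervals and points. Each component of $E$ is therefore an $\mathbb S^3$-bundle over the circle, or a tube with none, one or both of its ends closed by caps.

A component without boundary would be all of $M$, and would be standard by (F5). So every component is a tube or a cap. In particular $E\ne M$, and so $Z\neq\emptyset$. We take $N=M\setminus\operatorname{int}E$. $\#$

Call a metric **$\Theta$-controlled** if $|\nabla^jRm|\le\Theta$ for $j\le2$, and every ball of radius $\Theta$ contains a point where $R\le2$ or $q=\frac16$.

**Proposition 4.2.** *There are universal constants $\Theta,\eta_1>0$ with the following property. Consider a maximal $\eta_1$-pinched solution on $M\times[0,T)$ with $T\ge\frac12$, where $M$ is not standard and has no essential incompressible space form. Then there is a nonempty compact domain $N\subset M$ such that:*

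(a) *the solution extends smoothly to time $T$ on an open set $V\supset N$;*

(b) *the components of $M\setminus N$ are tubes and caps, finite in number;*

(c) *each boundary sphere of $N$ is the center of a $\delta_0$-neck in $(V,g(T))$, and attaching the balls of Lemma 2.3 to $(N,g(T))$ gives a closed $\Theta$-controlled manifold $\hat M$.*

**Proof.** Apply Theorem 4.1 with $\tau=\frac14$ at a time $t\in[\frac14,T)$, and put $V=\{d_t(\cdot,Z)<D+3/\delta\}$. The necks centered on $\partial N$ have curvature greater than $1$, so they lie in $V$.

Each point of $V\setminus Z$ is within $D+3/\delta$ of a point where $R=1$. By Proposition 3.7, $R(\cdot,t)$ is bounded on $V$ by a universal constant, provided that $\eta_1$ is small.

Proposition 3.2(ii) gives $|\partial_tU|\le C(U+4)^2$ on $[\frac14,T)$. So if $T-t$ is smaller than a universal constant, the curvature and each of its derivatives are universally bounded on $V\times[t,T)$. Hence $g(T)$ exists on $V$. Taking $T-t$ smaller still, we arrange that at time $T$ the necks are $\delta_0$-necks, that $R\le2$ on $Z$, and that lengths in $V$ have at most doubled.

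The curvatures of these necks lie between universal positive bounds. So Lemma 2.3(b) gives the derivative bounds on $\hat M$.

Finally, follow a shortest $g(t)$-path from a point of $N$ to $Z$. It either reaches $Z$ within $N$ or first meets $\partial N$. Thus every point of $\hat M$ is within a universal distance of $Z$ or of the tip of an attached ball. At a tip, $q=\frac16$. $\#$

## 5. Ricci Flow with Surgery for Four-manifolds

Proposition 4.2 turns a lifespan of at least $\frac12$ into a $\Theta$-controlled metric. The next lemma goes in the other direction, and only $\eta$ has to be adjusted.

**Lemma 5.1.** *For every $\Theta$ there is $\eta_2>0$ with the following property. Consider a maximal $\eta_2$-pinched solution on $M\times[0,T)$ with $\Theta$-controlled initial metric, where $M$ is not standard and has no essential incompressible space form. Then $T\ge\frac12$.*

**Proof.** Suppose that there are counterexamples with $\eta_i\to0$ and $T_i<\frac12$. By the usual doubling time estimate and (F2), there is $\tau=\tau(\Theta)>0$ such that $T_i>\tau$ and
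$$|Rm|+|\partial_tRm|\le C(\Theta)\quad\text{on }[0,\tau].\tag{5.1}$$
Choose $t_i\in[\tau,T_i)$ and points $y_i$ with $R(y_i,t_i)\to\infty$. We may assume that $t_i$ converges.

For each fixed $\epsilon>0$, Theorem 4.1 applies for large $i$ to the solutions with metrics multiplied by $\epsilon$. It yields a point where $R(\cdot,t_i)\le\epsilon$. So there are points $p_i$ with $R(p_i,t_i)\to0$.

On a minimizing geodesic of $g_i(t_i)$ from $p_i$ to $y_i$, choose $x_i$ with $R(x_i,t_i)=10$. Then $d_{t_i}(x_i,y_i)\to\infty$ by Proposition 3.7, and $d_{t_i}(x_i,p_i)\to\infty$ by Proposition 3.2(i). Lemma 3.6 gives $q(x_i,t_i)\to0$.

Fix $s\in(0,\tau)$ and $L$. By Lemma 3.4, uniformly on $B_{t_i}(x_i,L)\times[s,t_i]$,
$$q\to0,\qquad R=\Big(\frac1{10}+\frac23(t_i-t)\Big)^{-1}+o(1)\ge\frac{30}{13}-o(1).$$
If $s$ is small in terms of $\Theta$, then (5.1) shows that $R>2$ and $q<\frac16$ on this ball at time $0$.

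For large $i$, the curvature on the ball is bounded throughout $[0,t_i]$ by a constant independent of $L$. So the ball contains $B_0(x_i,\Theta)$ if $L$ is large. This contradicts the assumption on the initial metric. $\#$

**Proof of Theorem 1.1.** Take $\Theta$ and $\eta_1$ from Proposition 4.2, then $\eta_2$ from Lemma 5.1, and put $\eta=\min(\eta_1,\eta_2)$. Let $\mathcal K$ and $\rho$ be given by Proposition 2.1 for this $\eta$ and the curvature operators of $g$.

The theorem is invariant under scaling. We multiply $g$ by a large constant and rescale $\mathcal K$ accordingly. Then $\rho\le\eta$, and the flow from $g$ exists at least until time $\frac12$. The set $\mathcal K$ still contains the cone $\mathcal O$.

We treat each connected component separately, running the Ricci flow on it until it becomes singular. If it is standard, we then discard it. Otherwise we replace it by the manifold $\hat M$ of Proposition 4.2, and treat the components of $\hat M$ in the same way. Three facts show that this procedure can always be continued.

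1. By (F1), Lemma 2.3(a) and convexity, the curvature always lies in $\mathcal K$. So all the solutions are $\eta$-pinched.

2. The manifold $\hat M$ has no essential incompressible space form. Such a hypersurface could be isotoped off the attached balls into a component of $N$. The boundary spheres of that component are simply connected, so by van Kampen's theorem its fundamental group injects into that of the manifold before surgery. The hypersurface would then have been incompressible and essential before the surgery.

3. Every nonstandard component flows for a time at least $\frac12$. This holds initially by our scaling, and afterwards by Proposition 4.2(c) and Lemma 5.1.

Let $R_0=\min R(\cdot,0)>0$. The inequality $R\ge(R_0^{-1}-t/2)^{-1}$ is preserved by the flow, since $\Box R\ge\frac12R^2$. It is preserved by surgery because of Lemma 2.3(a). So nothing survives beyond the time $2/R_0$.

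By the third fact, any chain of successive surgeries has length at most $4/R_0$. Each surgery produces finitely many components. So only finitely many components ever occur.

Let $t_1<\dots<t_{m+1}$ be their singular times, and let $M_k$ be the union of those present on $[t_k,t_{k+1})$. Let $N_k$ be the union of the components that are not singular at $t_{k+1}$ and the domains $N$ in the singular nonstandard components. Define $\Omega_k$ in the same way, with $V$ in place of $N$. Then (i), (ii) and (iii) hold by Proposition 4.2. A nonstandard component always has a successor, so (iv) holds. $\#$

**Proof of Corollary 1.2.** A component is recovered from its $\hat M$ by removing balls and gluing in tubes and caps. By (F5), it is a connected sum of the components of $\hat M$ with copies of $\mathbb{RP}^4$ and of the two $\mathbb S^3$-bundles over the circle. The corollary follows by backward induction. $\#$

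**Remark 5.2.** For connected $M$, one can also make the pieces in (iii) the connected components of $M_k\setminus N_k$. The price is positive isotropic curvature after the surgery, which Theorem 1.1 of [CZ] does not assert.

If $M$ is standard, take $m=0$. Otherwise take $N$ at the first singular time. By Corollary 1.2, finitely many disjoint spheres cut $\hat M$ into punctured standard manifolds, and we can isotope them into $\operatorname{int}N$. Delete from $N$ thin collars of these spheres and of one small geodesic sphere. Then fill in all boundary spheres with balls.

Extend the metric arbitrarily, except that the small geodesic ball is to be extended to an $\mathbb S^4$ of positive scalar curvature. This is possible by doubling a slightly larger ball [GL]. The resulting manifold $M_1$ has standard components, and its flow becomes singular in finite time. So (i)–(iv) hold with $m=1$.

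## Appendix. Two Computations

**Proof of Lemma 2.2.** Normalize $a=1$, and write $A=I+X$, $C=I+Y$ and $|B|^2=3s^2$. Then $a'=3+s^2$. With $n=|X|^2+|Y|^2+2|B|^2$, the system (2.1) gives
$$\tfrac12n'=9\det X+9\det Y+3\langle X,BB^T\rangle+3\langle Y,B^TB\rangle+12s^2+12\det B.$$
Since $q=\frac16-n/(36a^2)$, we get
$$18q'=(3+s^2)n-\tfrac12n'=6s^2+6s^4-12\det B+F(X,BB^T)+F(Y,B^TB),$$
where
$$F(X,S)=(3+s^2)|X|^2-9\det X-3\langle X,S\rangle.$$

Let $x\le\frac23$ be the largest eigenvalue of the trace-free matrix $X$. Then $\det X\le x^3/4$ and $|X|^2\ge\frac32x^2$. Hence $9\det X\le\frac32x|X|^2\le|X|^2$, and likewise for $Y$. This settles the case $s=0$.

For $s>0$, write $BB^T=s^2(I+E)$, where $E$ is trace-free and $|E|^2=6\zeta^2$. Here $0\le\zeta\le1$, because $BB^T\ge0$. We have
$$\det(I+E)=1-3\zeta^2+\det E\le1-3\zeta^2+2\zeta^3\le(1-\zeta^2)^2,$$
so $\det B\le s^3(1-\zeta^2)$. The trace-free part of $B^TB$ has the same norm as that of $BB^T$. Therefore
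$$18q'\ge6s^2(1-s)^2+\sum_{\xi=|X|,|Y|}\Big((2+s^2)\xi^2-3\sqrt6\,s^2\xi\zeta+6s^3\zeta^2\Big).$$
The quadratic form in $(\xi,\zeta)$ is positive definite, because $\frac94s<2+s^2$. So $q'\ge0$. Equality forces $X=Y=0$, $\zeta=0$, $s=1$ and $\det B=1$. Then $B\in SO(3)$ and the operator is cylindrical. $\#$

**Remark.** We used (F4) only for metrics that also satisfy $\max(a_3,c_3)\le\frac43a$. This case follows from the computation above.

For $\epsilon>0$, the cone $\{q\ge\epsilon,\ \max(a_3,c_3)\le\frac53a\}$ is invariant, by Lemma 2.2 and by (2.5) with $b_3^2<3a^2$. When $a=1$, we have $q'\ge cn$ on this cone. Near $n=0$ this follows from the formula for $q'$, and elsewhere from compactness. The improvement step with $\phi=\sqrt n$, $\psi=a$ and $k=0$ then gives $\sqrt n\le\Lambda a^{1-\sigma}$. Hamilton's convergence criterion [Ha2, Section 5] states that under such an estimate the normalized flow converges to a round metric.

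**Proof of Lemma 2.3.** Normalize $Q=6$. Let $s$ be the axial coordinate and $g_0$ the unit cylinder. Fix a smooth function $h(s)$ such that $h=0$ for $s\le0$, $h=e^{-1/s}$ for small $s>0$, $0<h\le1$ for $s>0$, and $h=1$ for $s\ge1$. Define $f$ by
$$f(0)=0,\qquad f_s=\tanh\int_0^sh,$$
so that $f_{ss}=h(1-f_s^2)$.

The metric $e^{-2f}g_0$ has spherical sectional curvature $K=e^{2f}(1-f_s^2)$ and radial sectional curvature $hK$. Its curvature operator is therefore
$$K\big((1-h)\mathrm{Cyl}+h\,\mathrm{Sph}\big).$$
Here $K\ge1$, since $(\log K)_s=2f_s(1-h)\ge0$. For $s\ge1$ the metric is part of a round sphere, and it closes up smoothly at $s=\infty$.

Let $\chi$ be a cutoff equal to $1$ for $s\le1$ and to $0$ for $s\ge2$. Put
$$\hat g=e^{-2f}\big(\chi\,\Phi^*g+(1-\chi)g_0\big).$$
Statement (b) is clear for small $\delta_0$.

As $s\downarrow0$, both $f$ and $f_s$ are $o(f_{ss})$. The formula for a conformal change of metric thus gives, in orthonormal frames,
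$$\widehat{Rm}=Rm+f_{ss}(\mathrm{Sph}-\mathrm{Cyl}+E_1)=(1-f_{ss})Rm+f_{ss}(\mathrm{Sph}+E_2),$$
where $|E_1|+|E_2|\le\mathrm{const}\cdot\delta_0+o(1)$. The operator $\mathrm{Sph}$ lies in the open cone $\mathcal O$ and has scalar curvature $12$. So (a) holds for $0\le s\le s_1$, where $s_1>0$ is fixed and $\delta_0$ is small.

For $s\ge s_1$, the curvature operators of $e^{-2f}g_0$ form a compact subset of $\mathcal O\cap\{R>6\}$. Those of $\hat g$ differ from them by $O(\delta_0)$. After decreasing $\delta_0$, statement (a) holds there too. $\#$
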